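\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gm}{\Gamma_{\min}}

\title[Quantitative hydrodynamic limit for tiling dynamics]{A quantitative hydrodynamic limit for lozenge tiling dynamics with boundaries and frozen regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
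We consider the reversible dynamics of lozenge tilings introduced by Luby, Randall and Sinclair, in which interlaced particles make jumps of length $n$ at rate $1/(2n)$. Laslier and Toninelli proved its hydrodynamic limit on the torus, in $\mathbb L^2$, for $C^2$ initial profiles whose slope stays away from the frozen ones. We prove the hydrodynamic limit in an arbitrary bounded domain, starting from an arbitrary tiling of the plane that is kept fixed outside the domain. Frozen regions are allowed and no regularity is assumed. The limit is the unique viscosity solution, in a suitable sense, of the singular and degenerate hydrodynamic equation.

The result is quantitative and uniform in the data. In a domain of diameter $L$, with high probability the height function stays within $O(L^{2/3}\log^5L)$ of the solution, simultaneously at all sites and at all times up to any fixed power of $L$. The same bound holds on the torus on the diffusive time scale.
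\end{abstract}

\maketitle

\section{Introduction}

An interface between two coexisting phases is expected to move deterministically on large scales. According to Spohn \cite{Spohn}, after diffusive rescaling its height should solve
\begin{equation}\label{eq:spohn}
\partial_t\psi=\mu(\nabla\psi)\sum_{i,j}\sigma_{i,j}(\nabla\psi)\,\partial_i\partial_j\psi ,
\end{equation}
where $(\sigma_{i,j})$ is the Hessian of the surface tension and $\mu$ is the mobility. For the Ginzburg--Landau model with strictly convex potential, this was proved by Funaki and Spohn \cite{FS} on the torus and by Nishikawa \cite{Nishikawa} with Dirichlet conditions. Armstrong and Dario \cite{AD} obtained a rate of convergence. In that model the equation is uniformly parabolic.

For the discrete interfaces associated with lozenge tilings, the slope is confined to a triangle, and on its boundary the equation is degenerate or singular. These extremal slopes cannot be avoided in natural domains such as the hexagon, where the interface has macroscopic frozen regions \cite{Kenyon}.

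We study the long-jump, or tower-move, dynamics of lozenge tilings. Luby, Randall and Sinclair \cite{LRS} designed it so that the mean volume between two ordered interfaces does not increase, and Wilson \cite{Wilson} showed that it relaxes diffusively. Laslier and Toninelli \cite{LT17} computed its mobility and conjectured that in a bounded domain the rescaled height converges uniformly to the solution of the Dirichlet problem for \eqref{eq:spohn}. In \cite{LT} they proved convergence in $\mathbb L^2$ on the torus, without a rate, for a $C^2$ initial profile with slopes in a compact subset of the open triangle. They left open the case of non-periodic boundary conditions, in particular those that force frozen regions. Later work on the single-flip dynamics \cite{LT23,AT} bounds mixing times by barrier arguments that do not identify the evolution. Aggarwal and Toninelli \cite[Sec.~1.2]{AT} point out that the hydrodynamic limit was available only for $C^2$ solutions, and that in the hexagon even well-posedness of the equation was unclear.

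\medskip

Here we solve the problem left open in \cite{LT}, with an error bound. We show that the hydrodynamic equation is well posed in every bounded open set, for all admissible data. We then show that in a domain of diameter $L$, with high probability,
\[
\sup_{t\le T}\sup_u|h(u,t)-\psi(u,t)|\le(\text{error in the data})+C\min(T,L^2)^{1/3}\log^5L ,
\]
where space, time and height are in lattice units and $T$ is at most polynomial in $L$. The constant depends neither on the domain nor on the data. See Theorem \ref{th:main}, which also covers the torus. In macroscopic units the rate is $L^{-1/3}\log^5L$.

\medskip

The proof in \cite{LT} uses entropy production and the classification of Gibbs states. Ours uses neither. We couple the interface with stationary ones, as Rezakhanlou \cite{Rez} did for attractive systems on the Euler scale, and we double the variables in the manner of Kruzhkov \cite{Kr} and Kuznetsov \cite{Ku}. There is one stationary interface for each tangent plane of a regularization of $\psi$. These interfaces play the role of the correctors in \cite{AD}; comparison with planar Gibbs states was used for tiling dynamics in \cite{CMT}. The main difficulty is to make all estimates uniform up to the boundary of the triangle of slopes, where jumps become arbitrarily long. The analytic part relies on standard viscosity techniques \cite{CIL}, and on the idea of restricting the test functions of a singular equation (see e.g.\ \cite{IS}). First-order viscosity solutions describe driven tiling dynamics in \cite{LeT,Zhang}.

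We do not expect the exponent $1/3$ to be optimal. Equilibrium fluctuations suggest a polylogarithmic error, which we have not been able to prove. We also do not treat the heat-bath variant of the dynamics considered in \cite{LT17}.

\subsection*{Organization of the article}
Section \ref{sec:model} defines the model and states the main theorem. Section \ref{sec:PDE} proves well-posedness of the equation and regularizes its solution. Section \ref{sec:eq} contains a coupling inequality and an equilibrium estimate for the current. Sections \ref{sec:drift} and \ref{sec:end} prove the error bound.

\section{Model and results}\label{sec:model}

\subsection{Tilings and height function}
Let $e_1,e_2$ be the standard basis of $\R^2$. Put $e_3=e_1+e_2$, $\partial_3=\partial_1+\partial_2$, $\nabla_if=f(\cdot+e_i)-f$ and $|x|=\max(|x_1|,|x_2|)$. The triangular lattice is $\Z^2$ with edges in the directions $e_1,e_2,e_3$, and we call $e_3$ the upward direction. For a slope $\rho\in\R^2$ write $\rho_3=1-\rho_1-\rho_2$, and let
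\[
\T=\{\rho:\rho_1,\rho_2,\rho_3>0\},\qquad S(x)=\sup_{\rho\in\T}\rho\cdot x=\max(0,x_1,x_2).
\]

\begin{Definition}
A function $f$ on $\R^2$ is \emph{admissible} if $f(x)-f(y)\le S(x-y)$ for all $x,y$; equivalently, if it is Lipschitz with $\nabla f\in\overline\T$ a.e. A \emph{height function} is a map $h:\Z^2\to\Z$ with $\nabla_ih\in\{0,1\}$ for $i=1,2,3$.
\end{Definition}

We extend height functions affinely to each triangular face, which makes them admissible. Up to an additive constant, they are in bijection with lozenge tilings of the plane. For $i=1,2$, the edge $(u,u+e_i)$ crosses a lozenge of type $i$ when $\nabla_ih(u)=1$. The edge $(u,u+e_3)$ crosses a lozenge of type $3$ when $\nabla_3h(u)=0$; we then say that there is a \emph{particle} at $u^*:=u+e_3/2$.

\subsection{The dynamics}
Let $\Box f(u)=f(u+e_1)+f(u+e_2)-f(u)-f(u+e_3)$. For $\varphi\in C^2$ with sufficient decay,
\begin{equation}\label{eq:parts}
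\sum_u\varphi(u^*)\Box f(u)=-\sum_uf(u)\int_{[-1/2,1/2]^2}\partial_1\partial_2\varphi(u+x)\,dx .
\end{equation}
For a height function $h$ put $\eps(u)=\Box h(u)$. The \emph{pattern} $(\nabla_1h,\nabla_2h,\nabla_3h)(u)$ is $111$ if $\eps=1$, it is $001$ if $\eps=-1$, and it is one of $000,101,011$ if $\eps=0$.

If $\eps=\eps(u)\neq0$, let $k=k(u)\ge1$ be the least integer (possibly $\infty$) such that there is a particle at $u^*-\eps ke_3$. The \emph{tower} of $u$ is
\[
\cT(u)=\{u^*-\eps\ell e_3:\ \ell=\tfrac12,\tfrac32,\dots,k-\tfrac12\}\subset\Z^2 .
\]
Along the segment from $u^*$ to any site of the tower, $\partial_3h=1$. Adding $\eps$ to $h$ on $\cT(u)$ moves the particle to $u^*$. These moves are exactly the particle jumps that respect interlacement \cite[Sec.~4]{LT}. Define the \emph{current} by $j(u)=k(u)/2$ if $\eps(u)\ne0$ and $j(u)=0$ otherwise. Thus $j(u)$ is the average of $\ell$ over the tower.

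\begin{Definition}[Dynamics in $\Lambda$]
Each $u\in\Z^2$ carries an independent Poisson clock of rate $1/2$, and each ring has an independent mark, uniform in $[0,1]$. If the clock at $u$ rings, $\eps(u)\neq0$ and the mark is at most $1/k(u)$, we add $\eps(u)$ to $h$ on $\cT(u)$, provided that $\cT(u)\subset\Lambda$. If $\cT(u)\not\subset\Lambda$ the move is \emph{blocked}.
\end{Definition}

We write $h(u,t)$ for the height at time $t$ and $h_0$ for the initial condition. In the notation of \cite{LT}, $e_3=-\hat e_3$ and $h(u,L^2t)=H(u,t)+\bar\rho^{(L)}\cdot u$.

\subsection{Hydrodynamic limit}
The macroscopic data are an open set $D\subset\R^2$ and an admissible function $\psi_0$. For an integer $L$ we consider two settings.
\begin{itemize}
\item[(D)] The sets $\Lambda$ and $D$ are contained in $[-L,L]^2$, and $h_0,\psi_0$ are arbitrary.
\item[(P)] $\Lambda=\Z^2$ and $D=\R^2$. There is a slope $\bar\rho$ with $\min_{i\le3}\bar\rho_i\ge\gamma>0$ such that $h_0$ and $\psi_0$ are \emph{periodic}, by which we mean $f(x+Lz)=f(x)+L\bar\rho\cdot z$ for $z\in\Z^2$. Sites that are congruent modulo $L$ share their clock and marks.
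\end{itemize}
In (D) the boundary condition is given by a tiling of the whole plane, as in \cite{LT15}. Every tiling of a convex lattice polygon extends to such a tiling.

With $s_i=\sin(\pi\rho_i)$, the hydrodynamic equation is
\begin{equation}\label{eq:PDE}
\partial_t\psi=\tfrac12\partial_3[V(\nabla\psi)]-\tfrac12\partial_1\partial_2\psi,\qquad V(\rho)=\frac{s_1s_2}{\pi s_3}.
\end{equation}
This is the equation $\partial_t\psi=\operatorname{div}W(\nabla\psi)$ of \cite{LT}, because the field defined there equals $W=(V/2-\rho_2/4,\,V/2-\rho_1/4)$. It is \eqref{eq:spohn} with $\mu=V/2$. We have $\partial_1V=s_2^2/s_3^2$ and $\partial_2V=s_1^2/s_3^2$. Hence the right-hand side of \eqref{eq:PDE} is $\tr(\mathsf A(\nabla\psi)D^2\psi)$, where
\[
\mathsf A(\rho)=\frac1{2s_3^2}\begin{pmatrix}s_2^2&s_1s_2\cos\pi\rho_3\\ s_1s_2\cos\pi\rho_3&s_1^2\end{pmatrix}
\]
is positive definite on $\T$. Note that $s_3\ge2\rho_3$ if $\rho_3\le1/2$, and $s_1,s_2\le s_3$ otherwise. So $s_i/s_3\le1/\rho_3$, and
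\begin{equation}\label{eq:Vbounds}
0\le V(\rho)\le\rho_2/\rho_3,\qquad 0\le\partial_iV(\rho)\le\rho_3^{-2}\quad(i=1,2).
\end{equation}

Let $\cB=\{(x,t)\in\R^2\times[0,\infty):t=0\text{ or }x\notin D\}$.

\begin{Definition}\label{def:sol}
Let $f$ be locally bounded on $\R^2\times[0,\infty)$ and admissible at each time (and periodic, if the data are). It is a \emph{subsolution} if it is upper semicontinuous and
\[
\partial_t\phi\le\tr(\mathsf A(\nabla\phi)D^2\phi)\quad\text{at }(x,t)
\]
whenever $\phi$ is smooth, $f-\phi$ has a local maximum at $(x,t)\notin\cB$, and $\nabla\phi(x,t)\in\T$. Supersolutions are defined symmetrically. A \emph{solution} is both a subsolution and a supersolution, and equals $\psi_0$ on $\cB$.
\end{Definition}

No condition is imposed at slopes in $\partial\T$. A classical solution with slopes in $\T$ is a solution in this sense. We measure the error in the data by
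\[
\delta_0=\sup_{u\in\Z^2}|h_0(u)-\psi_0(u)|+2\,d_H(\Z^2\setminus\Lambda,\ \R^2\setminus D),
\]
where $d_H$ is the Hausdorff distance. The second term is absent in setting (P).

\begin{Theorem}\label{th:main}
\begin{enumerate}
\item[(i)] In both settings there is a unique solution $\psi$.
\item[(ii)] Fix $A\ge3$ and $\gamma>0$. In setting (D) let $1\le T\le L^A$ and $T_*=\min(T,L^2)$. In setting (P) let $1\le T\le L^{5/2}$ and $T_*=T$. There is $C=C(A,\gamma)$ such that, for $L\ge C$,
\begin{equation}\label{eq:main}
\mathbb P\Big(\sup_{t\le T}\sup_{u\in\Z^2}|h(u,t)-\psi(u,t)|>\delta_0+C\,T_*^{1/3}\log^5L\Big)\le L^{-A}.
\end{equation}
\end{enumerate}
\end{Theorem}

Definition \ref{def:sol} is invariant under the scaling $\psi\mapsto L\psi(\cdot/L,\cdot/L^2)$. The theorem therefore gives the following.

\begin{Corollary}
Let $D\subset[-1,1]^2$ be open, let $\psi_0$ be admissible and let $\psi$ be the solution. Run the dynamics in $\Lambda_L\subset[-L,L]^2$ from $h_0^L$, and set
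\[
\delta_L=\sup_u|L^{-1}h_0^L(u)-\psi_0(u/L)|+2d_H\big(L^{-1}(\Z^2\setminus\Lambda_L),\R^2\setminus D\big).
\]
For every $A\ge3$ and large $L$, with probability at least $1-L^{-A}$,
\[
\sup_{t\le L^A}\sup_u|L^{-1}h(u,L^2t)-\psi(u/L,t)|\le\delta_L+C(A)L^{-1/3}\log^5L .
\]
\end{Corollary}

For example, $\delta_L=O(1/L)$ for the hexagon started from its minimal or maximal tiling.

\begin{Remark}
In \cite{LT} the mean slope $\bar\rho^{(L)}$ only converges to $\bar\rho\in\T$. To cover this case, apply Theorem \ref{th:main} with $\psi_0=h_0$. The rescaled solutions are equicontinuous by \eqref{eq:time} below. Their limit points are solutions, by the usual stability argument and because $\T$ is open. By uniqueness they converge locally uniformly whenever the rescaled initial conditions do. Moreover $|h(u,t)-h_0(u)|$ is at most the total number of rings, so the exceptional event in \eqref{eq:main} does not affect second moments. Thus the hydrodynamic limit of \cite[Th.~2.7]{LT} holds for every admissible initial profile.
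\end{Remark}

\subsection{Short sketch of the proof}
Up to regularization, we study
\[
\sum_u\iint\exp\Big(\lambda\big[h(u,t)-\psi(v,s)-\Phi(u-v)-\beta(t-s)\big]\Big)\,dv\,ds ,
\]
where $\Phi$ is a smooth approximation of $S$ and $\beta$ penalizes time differences. As long as this quantity is polynomial in $L$, the difference $h-\psi$ is at most $\lambda^{-1}$ times logarithms. Since $\Phi\approx S$, points outside the domain contribute little, whatever its shape.

For each $(v,s)$ we correct the exponent by the fluctuation of a stationary interface of slope $\nabla\psi(v,s)$, driven by the same clocks as $h$. The relative drift of the corrected sum is bounded by terms of order $\lambda^2$, which cancel on integration in $(v,s)$: those containing the unknown current of $h$ are derivatives in $v$, and the others form the weak formulation of \eqref{eq:PDE}. The remaining error has order $\lambda^3$, up to logarithms. This allows $\lambda\approx T^{-1/3}$.

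\section{The limit PDE}\label{sec:PDE}

\subsection{Reduction to a periodic setting}
In setting (D), take $\bar\rho=(1/3,1/3)$ and replace $f\in\{h_0,\psi_0\}$ by
\[
x\mapsto\min\{f(y)+\bar\rho\cdot z+S(x-y-z):\ |y|\le2L,\ z\in24L\Z^2\},
\]
with $x,y\in\Z^2$ when $f=h_0$. The new function is admissible and periodic with period $24L$. It equals $f$ on $[-2L,2L]^2$, because $\bar\rho\cdot z+S(-z)\ge|z|/3\ge8L$ for $z\ne0$. Periodize $\Lambda$, $D$ and the clocks as well. Inside $[-2L,2L]^2$ this changes neither the dynamics nor the notion of solution, and $\delta_0$ increases by at most $2$.

After renaming $24L$ as $L$, it suffices to treat setting (P) with $\Lambda$ and $D$ arbitrary $L\Z^2$-invariant sets, where $T\le L^A$ and either $T_*=T\le L^{5/2}$, or
\begin{equation}\label{eq:confined}
T_*=L^2<T\quad\text{and}\quad\cos\big(2\pi(u_1-u_2)/L\big)\ge\tfrac12\ \text{ for all }u\in\Lambda .
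\end{equation}
We work in this framework from now on. Constants $c,C$ depend only on $A$ and $\gamma$. The reflection $f\mapsto-f(-\,\cdot)$, together with $(\Lambda,D)\mapsto(-\Lambda,-D)$, preserves the framework, the dynamics and the equation. So in \eqref{eq:main} we only need to bound $h-\psi$ from above.

\subsection{A family of test functions}
For $R>0$ define
\[
\Phi_R(x)=\max_{\rho\in\T}\Big\{\rho\cdot x+R\sum_{i=1}^3\log\rho_i\Big\}=R\,\Phi_1(x/R).
\]
This function is smooth and convex, and $\Phi_R(0)\le0$. The maximizer is $p(x)=\nabla\Phi_R(x)\in\T$. As for every slope, $p_3=1-p_1-p_2$.

\begin{Lemma}\label{le:Phi}
\begin{enumerate}
\item[(a)] $|x|\le R/\min_ip_i(x)\le3R+2|x|$.
\item[(b)] $|\partial_lp_i|\le p_i^2/R$ for $l\le2$ and $i\le3$. The third derivatives of $\Phi_R$ are $O(R^{-2})$, and $\tr(\mathsf A(p)D^2\Phi_R)\le2/R$.
\item[(c)] If $f$ is admissible and periodic and $R\le L$, then, with $\omega_R=CR\log(2L/R)$,
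\[
f(x)-f(y)-\Phi_R(x-y)\le\min\{\omega_R,\ CL-\tfrac\gamma2|x-y|\}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $x_3=0$. The maximizer is $p_i=R/(\alpha-x_i)$, with $\alpha$ fixed by $\sum p_i=1$. The largest $p_i$ lies in $[1/3,1]$, so $R\le\alpha-S(x)\le3R$. This gives (a).

Differentiating, we find $\partial_lp_i=R^{-1}p_i^2\big(\delta_{il}-p_l^2/\sum_np_n^2\big)$, which gives the first two claims of (b). The trace equals $\frac12\partial_3[V(p)]-\frac12\partial_1p_2$, and $\partial_3p_l=-\partial_lp_3$ for $l\le2$. By \eqref{eq:Vbounds} it is at most $3/(2R)$.

Since $\Phi_R=\alpha-3R+R\sum\log p_i$, we have
\[
S(x)-\Phi_R(x)\le2R+3R\log(3+2|x|/R).
\]
For $R\le L$ this is at most $CL+\gamma|x|/2$. Periodicity gives
\[
f(x)-f(y)\le\bar\rho\cdot(x-y)+L\le S(x-y)-\gamma|x-y|+L,
\]
and the second bound in (c) follows. For the first bound we may then assume $|x-y|\le2CL/\gamma$, and use $f(x)-f(y)\le S(x-y)$.
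\end{proof}

\subsection{Existence and uniqueness}

\begin{Proposition}\label{prop:comp}
If $f$ is a subsolution, $g$ is a supersolution and $f\le g$ on $\cB$, then $f\le g$ everywhere.
\end{Proposition}

\begin{proof}
Otherwise there are $t_1,\delta>0$ such that the supremum of
\[
f(x,t)-g(y,t)-\Phi_R(x-y)-\delta/(t_1-t)
\]
over $x,y\in\R^2$ and $t<t_1$ exceeds $\delta$ for every $R$. Choose $R$ with $\omega_R<\delta$. By periodicity and Lemma \ref{le:Phi}(c), the supremum is attained. If $(x,t)$ or $(y,t)$ belongs to $\cB$, the same lemma, applied to $g$ or to $f$, bounds the expression by $\omega_R$. So at a maximum neither point belongs to $\cB$.

Now replace $g(y,t)$ by $g(y,s)+n(t-s)^2$, with $s\in[0,t_1]$. As $n\to\infty$, the maximum points accumulate, modulo periods, at those of the previous problem. For large $n$ they are therefore interior. The theorem of sums \cite[Th.~3.2]{CIL} provides a limiting superjet of $f$ and a limiting subjet of $g$ with the same spatial gradient $p(x-y)\in\T$, with spatial Hessians $X\le X'$, and with time derivatives whose difference is $\delta/(t_1-t)^2$. As $\T$ is open, Definition \ref{def:sol} applies to these limiting jets. Hence $\delta/(t_1-t)^2\le\tr(\mathsf A(p)(X-X'))\le0$, a contradiction.
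\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Uniqueness follows from Proposition \ref{prop:comp}. By Lemma \ref{le:Phi}, for $R\le L$ the function
\[
g_R(x,t)=\min_y\{\psi_0(y)+\Phi_R(x-y)\}+\omega_R+2t/R
\]
is a supersolution, and $\psi_0\le g_R\le\psi_0+\omega_R+2t/R$. If $D\ne\R^2$, put
\[
g_0(x)=\min_{y\notin D}\{\psi_0(y)+S(x-y)\}.
\]
Then $g_0\ge\psi_0$, with equality outside $D$. It is a supersolution, because all subgradients of $S$ away from $0$ lie in $\partial\T$. Reflection gives the corresponding subsolutions.

We apply Perron's method. Let $\psi$ be the supremum of all subsolutions that are at most $\psi_0$ on $\cB$. By comparison with the barriers above, its semicontinuous envelopes $\psi^*,\psi_*$ both equal $\psi_0$ on $\cB$. They are admissible and periodic.

The proofs of \cite[Lemmas 4.2 and 4.4]{CIL} involve only slopes close to that of the given test function, so they apply here. The first shows that $\psi^*$ is a subsolution, whence $\psi=\psi^*$. If $\psi_*$ were not a supersolution, the second would produce a larger subsolution by replacing $\psi$ with $\max(\psi,\phi)$ in a small ball and its translates, where $\nabla\phi\in\T$. This replacement preserves admissibility, contradicting maximality. So $\psi_*$ is a supersolution, and comparison gives $\psi^*\le\psi_*$.
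\end{proof}

Starting the barriers at time $s$ also gives
\begin{equation}\label{eq:time}
|\psi(x,t)-\psi(x,s)|\le\omega_R+2|t-s|/R\qquad(0<R\le L).
\end{equation}

\subsection{Regularization}
From now on $L$ is large. Let $M\ge1$ be a constant, let $6\le R\le L/M$, and put $\beta(t)=4\sqrt{1+t^2}/R$. For $(v,s)\in\R^3$, $t\ge0$ and a time shift $t_0\ge0$, define
\begin{align}
\Psi(v,s)&=\min_{v_0\in\R^2,\ s_0\ge0}\{\psi(v_0,s_0)+\Phi_{MR}(v-v_0)+\beta(s-s_0)\},\label{eq:Psi}\\
\Gamma(x,t;v,s)&=\Psi(v,s)+\Phi_R(x-v)+2\beta(t+t_0-s),\notag\\
\Gm(x,t)&=\min_{v,s}\Gamma(x,t;v,s).\notag
\end{align}
The minimum in \eqref{eq:Psi} is attained, by Lemma \ref{le:Phi}(c) and \eqref{eq:time}. The function $\Psi$ is admissible and periodic in $v$, $4/R$-Lipschitz in $s$, and semiconcave. Comparing $(v,s)$ with $(x,t+t_0)$ gives
\begin{equation}\label{eq:decay}
\Gamma-\Gm\ge\tfrac\gamma2|x-v|+\tfrac4R|t+t_0-s|-CL .
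\end{equation}
Let $\cN$ be the set of $(v,s)$ for which some minimizer in \eqref{eq:Psi} lies in $\cB$. We only consider points $(v,s)$ where $\Psi$ is differentiable, and we write $\rho=\nabla\Psi(v,s)$ and $p=\nabla\Phi_R(x-v)$.

\begin{Lemma}\label{le:reg}
One can choose $M=M(\gamma)$ and $t_0=CR^2\log L$ so that:
\begin{enumerate}
\item[(a)] $|\Gm-\psi|\le CR\log L$, and $\min_i\rho_i\ge2500R/L$.
\item[(b)] If $\Gamma\le\Gm+R$, then $p_3\le25\rho_3$ and $|x-v|\le L/100$, and all minimizers in \eqref{eq:Psi} have $s_0>0$.
\item[(c)] For a.e.\ $s$ and every Lipschitz function $F\ge0$ of $v$ that decays exponentially together with its gradient,
\[
\int F\,\partial_s\Psi\,dv\ge\frac12\int\big(\rho_2\,\partial_1F-V(\rho)\,\partial_3F\big)dv-\int F\,\mathbf 1_\cN\,dv .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $(v_0,s_0)$ be a minimizer, so that $\rho=\nabla\Phi_{MR}(v-v_0)$. Comparing it with $(v,s_0)$ and using Lemma \ref{le:Phi}(c), we get $|v-v_0|\le CL$, with $C$ independent of $M$. By Lemma \ref{le:Phi}(a), $\rho_i\ge MR/((3+2C)L)$. This fixes $M$.

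By Lemma \ref{le:Phi}(c) and \eqref{eq:time},
\[
\Gamma\ge\psi(x,t+t_0)-CR\log L+\tfrac2R|t+t_0-s_0| .
\]
On the other hand $\Gm\le\psi(x,t+t_0)+2$. Hence, for a suitable $t_0=C'R^2\log L$, the equality $s_0=0$ forces $\Gamma>\Gm+R$. The same two inequalities and \eqref{eq:time} complete the proof of (a).

Let $q=\nabla\Phi_{(M+1)R}(x-v_0)$ and $I(z)=z-1-\log z\ge0$. Replacing $v$ by $(v_0+Mx)/(M+1)$ shows that
\begin{align*}
\Gamma-\Gm&\ge\Phi_{MR}(v-v_0)+\Phi_R(x-v)-\Phi_{(M+1)R}(x-v_0)\\
&=MR\sum_iI(q_i/\rho_i)+R\sum_iI(q_i/p_i),
\end{align*}
where the identity follows from the formula for the maximizers. If $\Gamma\le\Gm+R$, all six ratios lie in $[0.15,3.2]$. Thus $\rho_i/25\le p_i\le25\rho_i$, and $|x-v|\le R/\min p_i\le L/100$. This proves (b).

By Alexandrov's theorem, $\Psi$ has a second-order expansion at almost every point. At such a point outside $\cN$, a test function touching $\Psi$ from below at $(v,s)$ touches $\psi$ from below at $(v_0,s_0)$, after translation. Therefore $\partial_s\Psi\ge\tr(\mathsf A(\rho)D^2\Psi)$. On $\cN$ we still have $D^2\Psi\le D^2\Phi_{MR}(v-v_0)$, so this inequality fails by at most $6/R\le1$.

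Mollify $\Psi(\cdot,s)$ to obtain $\Psi_n$. Its gradients stay in a compact subset of $\T$, and its Hessians are bounded above. Both converge a.e.\ to those of $\Psi$ \cite[Ch.~6]{EG}. By Fatou's lemma,
\[
\limsup_n\int F\tr(\mathsf A(\nabla\Psi_n)D^2\Psi_n)\,dv\le\int F(\partial_s\Psi+\mathbf 1_\cN)\,dv .
\]
Integrating by parts on the left, using the divergence form \eqref{eq:PDE}, gives (c).
\end{proof}

\section{Coupling and equilibrium estimates}\label{sec:eq}

\subsection{A coupling inequality}
Let $h,h'$ be height functions and $d=h-h'$. Primed quantities refer to $h'$. Update both at $u$ with the same mark, assuming that the towers are finite and ignoring blocking. Let $\tilde d$ be the new difference.

\begin{Lemma}\label{le:coup}
Let $\Theta:\Z\to\R$ be convex. There is $n\in\{d(u)-1,d(u)\}$, independent of the mark, such that $\theta=\Theta(n+1)-\Theta(n)$ satisfies
\begin{gather}
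\Theta(\tilde d(z))-\Theta(d(z))\le\theta\,(\tilde d(z)-d(z))\quad\text{for all }z,\label{eq:coup1}\\
\theta\,(\eps(u)-\eps'(u))\le\Box(\Theta\circ d)(u).\label{eq:coup2}
\end{gather}
\end{Lemma}

\begin{proof}
Towers of opposite signs are disjoint, so $|\tilde d-d|\le1$. For \eqref{eq:coup1} it is thus enough that $d$ increases only where $d\le n$ and decreases only where $d\ge n+1$. Note that $d$ is non-decreasing in the upward direction along a tower of $h$, and non-increasing along a tower of $h'$. Up to exchanging $h$ and $h'$ and reflecting $\Theta$, there are four cases.

\emph{Case $\eps=1$, $\eps'\le0$.} Take $n=d(u)$. The function $d$ can only increase, and $d\le n$ on $\cT$. If $\eps'=-1$, then also $d\le d(u+e_3)=n$ on $\cT'$. The pattern of $d$ is $111$, $010$ or $100$ if $\eps'=0$, and $110$ if $\eps'=-1$. In each case \eqref{eq:coup2} is an equality.

\emph{Case $\eps=-1$, $\eps'=0$.} Take $n=d(u+e_3)-1$. The function $d$ can only decrease, and $d\ge n+1$ on $\cT$. Its pattern is $(0,0,1)$, $(-1,0,0)$ or $(0,-1,0)$, and again \eqref{eq:coup2} is an equality.

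\emph{Case $\eps=\eps'\neq0$, $k\le k'$.} Both sides of \eqref{eq:coup2} vanish. If $h'$ moves then so does $h$. So either $d$ is unchanged, or it changes by $\eps$ on $\cT$, where $d=d(u)$, or it changes by $-\eps$ on $\cT'\setminus\cT$, where $\eps(d-d(u))\ge1$. Take $n=d(u)$ if $\eps=1$ and $n=d(u)-1$ if $\eps=-1$.

\emph{Case $\eps=\eps'=0$.} Nothing moves. The right-hand side of \eqref{eq:coup2} vanishes unless the pattern of $d$ is $\pm(1,-1,0)$, and then it is non-negative by convexity.
\end{proof}

Write $\langle\cdot\rangle_\cT$ for the average over a tower. A tower of length $k$ moves with probability $1/k$. Hence, for $\varphi\ge0$, the mean change of $\sum\varphi\,\Theta(d)$ at a ring of $u$ is at most
\begin{equation}\label{eq:coup3}
\varphi(u^*)\Box(\Theta\circ d)(u)+\theta\eps\langle\varphi-\varphi(u^*)\rangle_{\cT}-\theta\eps'\langle\varphi-\varphi(u^*)\rangle_{\cT'} .
\end{equation}

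\subsection{Gibbs states}
For $\rho\in\T$, let $\pi_\rho$ be the translation invariant ergodic Gibbs state of slope $\rho$. We use three known facts.
\begin{enumerate}
\item[(G1)] Given the heights outside a finite box, $h$ is uniform among their extensions \cite{KOS}. This conditional law is stationary for the dynamics in the box, since the rates are symmetric.
\item[(G2)] The lozenges of type $i$ along a lattice line of direction $e_i$ form the determinantal process with kernel $\sin(\pi\rho_i(a-b))/(\pi(a-b))$ \cite{OR,Kenyon}. Their number on $n$ consecutive edges is therefore distributed as a sum of independent Bernoulli variables \cite{HKPV}. Its mean is $n\rho_i$ and its variance is at most $C\log(2n)$, uniformly in $\rho$.
\item[(G3)] $\pi_\rho(j(0))=V(\rho)$. This is the sum of the identities
\[
\pi_\rho(|\eps|/2)=\rho_1\rho_2+\rho_3V,\qquad\pi_\rho(|\eps|(k-1)/2)=-\rho_1\rho_2+(1-\rho_3)V
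\]
in \cite[Sec.~6]{LT}, which come from \cite{LT17,CF}.
\end{enumerate}

Put $\xi=\log^2L$. An event is \emph{rare} if its probability is at most $e^{-c\xi}$ for large $L$. A union of polynomially many uniformly rare events is rare. Call $h$ \emph{flat} with slope $\rho$ if
\[
|h(u)-h(u')-\rho\cdot(u-u')|\le\xi\qquad\text{for }|u|,|u'|\le L^3 .
\]
By (G2) and Bernstein's inequality, non-flatness is rare under $\pi_\rho$, uniformly in $\rho$. Within the flat region, towers satisfy $(k-1)\rho_3\le\xi$, so $k\le2\xi/\rho_3$. Finally, (G2) shows that $n$ consecutive vertical edges carry no particle with probability at most $e^{-n\rho_3}$. Thus $\pi_\rho(j^2)\le C/\rho_3^2$.

\subsection{Fluctuations of the current}

\begin{Proposition}\label{prop:flux}
Let $\rho\in\T$ with $\rho_3\ge1/L$, and put $m=\lceil1/\rho_3\rceil$. Outside an event that is rare under $\pi_\rho$, uniformly in $\rho$, all functions $f$ supported in $\{|u|\le L\}$ satisfy
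\begin{equation}\label{eq:flux}
\Big|\sum_uf(u)\big(j(u)-V(\rho)\big)\Big|\le\xi^4m\Big(\|\nabla_1f\|_1+m\|\nabla_3f\|_1+\frac{\|f\|_1}L\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Write $u=ye_1+xe_3$, so that $x=u_2$, and let $Q_r=\{|y|\le r,\ |x|\le rm\}$. The scales $r,\ell$ below are powers of $2$ in $[r_0,L]$, where $r_0$ is the first power of $2$ above $100\xi$.

Let $b$ be the fourfold convolution of $\mathbf 1_{[-1/2,1/2]}$. It is $C^2$ and supported in $[-2,2]$. Put
\[
\chi_r(u)=\frac1{r^2m}\,b\Big(\frac yr\Big)\,b\Big(\frac x{rm}\Big).
\]
This is a probability on $\Z^2$, and $\chi_{2r}=\nu_r*\chi_r$. Here $\nu_r$ is the centred fourfold convolution of the uniform law on $\{0,re_1\}+\{0,rme_3\}$.

Let $J=\min(j,\xi m)-V(\rho)$; flatness makes the truncation inactive. Let $\bar J_r(u)$ be the conditional expectation of $\chi_r*J(u)$ given the height differences outside $u+Q_{10r}$.

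\smallskip
\emph{Step 1: $|\bar J_r(0)|\le C\xi^2m/r$ outside a rare event.}
Let $e^{-c_0\xi}$ bound the probability of non-flatness. Fix a sign $\varsigma$ and an event $\mathcal A$, determined by the height differences outside $Q_{10r}$, with $\pi_\rho(\mathcal A)\ge e^{-c_0\xi/2}$. It suffices to prove
\begin{equation}\label{eq:step1}
\varsigma\,\pi_\rho\big(\chi_r*J(0)\mid\mathcal A\big)\le C\xi^2m/r,
\end{equation}
since then $\{\varsigma\bar J_r(0)>C\xi^2m/r\}$ cannot be such an event.

Let $\vartheta=4\xi/r\le1/25$ and $\rho'=\rho+\varsigma\vartheta\rho_3e_2$. If $\rho'\notin\T$, then $\varsigma=-1$ and $\rho_2\le\vartheta\rho_3$. In that case $V(\rho)\le\vartheta$ by \eqref{eq:Vbounds}, and \eqref{eq:step1} follows from $j\ge0$.

Otherwise take $h\sim\pi_\rho(\cdot\mid\mathcal A)$ and $h'\sim\pi_{\rho'}$. Choose their additive constants so that, at a fixed site just outside $Q_{10r}$, they are within $1$ of $\rho\cdot u$ and of $\rho'\cdot u-3\vartheta\rho_3rm$ respectively. Run both in $Q_{10r}$ with the same clocks and marks. Given the outside heights this is a finite Markov chain. Taking a Ces\`aro limit, we may therefore assume that the pair is stationary; the marginals are unchanged by (G1).

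Outside a rare event both functions are flat. Then, on $Q_{10r}$, the towers have length at most $4\xi m$, and
\[
|d(u)-\vartheta\rho_3(3rm-\varsigma x)|\le2\xi+2 .
\]
In particular $|d|\le C\xi$ there. Also, $d\ge1$ on the support of $\chi_r$, and $d\le-1$ on the support of $\tilde\chi_r=\chi_r(\cdot-6\varsigma rme_3)$.

Let $\varphi$ be the compactly supported function on $\R^2$ with $\partial_3\varphi=\varsigma r(\chi_r-\tilde\chi_r)$. It is supported in $Q_{8r}$ and satisfies
\[
0\le\varphi\le1,\qquad|D^2\varphi|\le Cr^{-2},\qquad|\partial_3^2\varphi|\le C(rm)^{-2}.
\]
On the flat event, apply \eqref{eq:coup3} with $\Theta(d)=d^+$. Only clocks in $Q_{9r}$ matter, and their moves are not blocked. By \eqref{eq:parts}, the first terms sum to $O(\xi m)$. Taylor's formula gives
\[
\eps\langle\varphi-\varphi(u^*)\rangle_\cT=-j(u)\,\partial_3\varphi(u)+O(\xi^2/r^2),
\]
and likewise for $h'$. Moreover $\theta=1$ on the support of $\chi_r$, and $\theta=0$ on that of $\tilde\chi_r$. So on the flat event the drift of $\sum\varphi\,d^+$ is at most
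\[
C\xi^2m-\frac{\varsigma r}2\sum_u\chi_r(u)\big(j(u)-j'(u)\big).
\]
The drift is always polynomially bounded in $L$, and its mean is zero by stationarity. Take expectations. By (G3) and the second moment bound, $j'$ contributes $V(\rho')$ up to an error $e^{-c\xi}$. By \eqref{eq:Vbounds}, $|V(\rho')-V(\rho)|\le C\xi m/r$. This proves \eqref{eq:step1}.

\smallskip
\emph{Step 2: $|\chi_\ell*J(0)|\le C\xi^3m/\ell$ outside a rare event.}
Put $X_{r_0}=\chi_{r_0}*J-\bar J_{r_0}$, and $X_r=\nu_{r/2}*\bar J_{r/2}-\bar J_r$ for $r>r_0$. Let $\nu_{r,\ell}=\nu_r*\nu_{2r}*\dots*\nu_{\ell/2}$, with $\nu_{\ell,\ell}$ the unit mass at $0$. Then
\begin{equation}\label{eq:tele}
\chi_\ell*J=\bar J_\ell+\sum_{r_0\le r\le\ell}\nu_{r,\ell}*X_r .
\end{equation}
Since $Q_r+Q_{5r}\subset Q_{10r}$, the variable $X_r(u)$ has mean zero given the outside of $u+Q_{10r}$. By (G1) it depends only on the height differences in $u+Q_{11r}$. It is always $O(\xi m)$, and by Step 1 it is at most $K=C\xi^2m/r$ in absolute value outside a rare event.

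The measure $\nu_{r,\ell}$ lives on $r\Z e_1+rm\Z e_3$. Its atoms are at most $(r/\ell)^2$, because a uniform law on $(\ell/r)^2$ points is one of its convolution factors. Split its support into $23^2$ classes, so that the boxes $u+Q_{11r}$ are disjoint within each class. Within a class, the $X_r(u)$ form a martingale difference sequence in any order.

Truncate these variables at $K$ and recentre them conditionally. This changes their weighted sum by at most $e^{-c\xi}$ in $\mathbb L^1$. Azuma's and Markov's inequalities then give $|\nu_{r,\ell}*X_r(0)|\le C\sqrt\xi\,Kr/\ell$ outside a rare event. There are $O(\sqrt\xi)$ scales in \eqref{eq:tele}, so the claim follows.

\smallskip
\emph{Step 3.} By translation invariance, we may assume that $h$ is flat and that the bound of Step 2 holds at all scales and all sites $|u|\le L^3$. With $\ell$ the largest scale,
\[
f=(f-\chi_{r_0}*f)+\sum_{r_0\le r<\ell}\chi_r*(f-\nu_r*f)+\chi_\ell*f .
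\]
For a probability $\nu$ on $Q_{2r}$ we have $\|f-\nu*f\|_1\le2r(\|\nabla_1f\|_1+m\|\nabla_3f\|_1)$. Pair the decomposition with $J$, using $|J|\le\xi m$ for the first term and Step 2 for the others. This gives \eqref{eq:flux}, even with $C\xi^{7/2}$ in place of $\xi^4$.
\end{proof}

\section{Computation of the drift}\label{sec:drift}

\subsection{Some preliminary definitions}
Set
\[
\lambda=T_*^{-1/3}(\log L)^{-3},\qquad B=6A+22,\qquad R=B\lambda^{-1}\log L .
\]
Then $\lambda\xi\to0$, $\xi/R\to0$ and $R=o(L)$, so Lemma \ref{le:reg} applies. Let $w=1$ if $T_*=T$. In case \eqref{eq:confined} let $w(x)=2+\cos(2\pi(x_1-x_2)/L)$, a weight borrowed from \cite{Wilson}. In both cases $\partial_3w=0$.

With $a=\delta_0+C_1R\log L$, define
\begin{gather*}
F(x)=w(x)\exp\big(\lambda[h(x,t)-a-\Gamma(x,t;v,s)]\big),\qquad Z=\sum_{u\in\Z^2}F(u),\\
\tau=\inf\big\{t:\ \max_{u\in\Z^2}[h(u,t)-a-\Gm(u,t)]\ge R/2\big\}.
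\end{gather*}
By Lemma \ref{le:reg}(a), the upper bound in \eqref{eq:main} follows from
\begin{equation}\label{eq:goal}
\mathbb P(\tau\le T)\le\tfrac12L^{-A}.
\end{equation}

In this section $(v,s)$ is fixed and $t<\tau$. We keep the notation $\rho=\nabla\Psi(v,s)$ and $p=\nabla\Phi_R(\cdot-v)$. Put $\ell_0=4\xi/\rho_3$, which is $o(L)$ by Lemma \ref{le:reg}(a).

\begin{Lemma}\label{le:F}
If the constant $C_1$ is large enough, then:
\begin{enumerate}
\item[(a)] $F\le L^B$, and $F(x)\le\exp\big(\lambda[CL-\frac\gamma2|x-v|-\frac4R|t+t_0-s|]\big)$.
\item[(b)] If $F(x)>1$, then $|x-v|\le L/100$, and $p_3\le30\rho_3$ within distance $2\ell_0$ of $x$.
\item[(c)] For $u\in\Z^2$, $F(u)\le1$ if $t=0$, or if $u\notin\Lambda$, or if $(v,s)\in\cN$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Before $\tau$ we have $F\le3\exp(\lambda[R/2+1+\Gm-\Gamma])$. Together with \eqref{eq:decay}, this gives (a). It also shows that $F>1$ implies $\Gamma\le\Gm+R$. Then (b) follows from Lemma \ref{le:reg}(b), since $1/p_3$ is $2/R$-Lipschitz and $\xi/R\to0$.

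If $t=0$ or $u\notin\Lambda$, then $h(u,t)=h_0(u)\le\psi(u,t)+\delta_0$, and we use Lemma \ref{le:reg}(a). Now let $(v_0,s_0)\in\cB$ be a minimizer in \eqref{eq:Psi}. If $s_0=0$, then $\Gamma>\Gm+R$, so $F\le1$. If $v_0\notin D$, then $h(v_0,t)\le\psi_0(v_0)+\delta_0=\psi(v_0,s_0)+\delta_0$. Applying Lemma \ref{le:Phi}(c) twice to $h$ gives $h(u,t)\le\Gamma+\delta_0+CR\log L$. This proves (c).
\end{proof}

By (a), the sum of $\min(F,1)$ over sites, or over the points $u^*$, is $O(L^2)$. So is its integral in $v$. Write $F=\kappa e^{\lambda h}$. The function $\kappa$ is smooth in $x$, and Lemma \ref{le:Phi}(b) gives
\begin{equation}\label{eq:kappa}
|D^n\kappa|\le C\lambda^n\kappa\qquad(n\le3).
\end{equation}

Along a tower of $h$ we have $\partial_3F=\lambda p_3F>0$. For $z=u^*-\eps\ell e_3\in\cT(u)$, define
\[
N(z)=\lambda\int_0^\ell(p_3F)(u^*-\eps re_3)\,dr,\qquad P(z)=\lambda\rho_3\int_0^\ell F(u^*-\eps re_3)\,dr .
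\]
With $\underline F=\min(F(z),F(u^*))$, we have
\begin{equation}\label{eq:NP}
F(z)=F(u^*)-\eps N(z),\qquad P(z)\ge\lambda\rho_3\ell\,\underline F .
\end{equation}
Let $N_u,P_u$ be the averages of $N(z),P(z)$ over $\cT(u)$. Set them to zero if $\eps(u)=0$, or if $\eps(u)=-1$ and the move is blocked. Put $\mathbf N=\sum_uN_u$ and $\mathbf P=\sum_uP_u$.

Blocked moves are handled as follows. Our functionals increase with $h$, so for an upper bound a blocked move with $\eps=1$ may be treated as performed. For a blocked move with $\eps=-1$, the tower lies above $u^*$ and contains a site outside $\Lambda$. Hence $F(u^*)\le1$, by Lemma \ref{le:F}(c).

\subsection{The uncorrected sum}
Let $\cL$ be the generator. A ring moves all translates of a tower. These are disjoint, because each period of a column contains at least $\gamma L$ particles, so that $k\le(1-\gamma)L$. We may therefore add up the contributions of the individual $u\in\Z^2$.

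\begin{Proposition}\label{prop:Z}
$\cL Z\le C\lambda^2Z-\frac\lambda4\mathbf N+L^4$.
\end{Proposition}

\begin{proof}
By \eqref{eq:NP}, an unblocked ring at $u$ changes $Z$ on average by
\[
(e^{\eps\lambda}-1)\langle F\rangle_\cT\le(e^{\eps\lambda}-1)F(u^*)-\tfrac\lambda2N_u .
\]
For blocked moves the right-hand side remains an upper bound, up to an error $\min(F(u^*),1)$. Next,
\[
(e^{\eps\lambda}-1)F(u^*)=\kappa(u^*)\Box e^{\lambda h}(u)+O(\lambda^2F(u)).
\]
By \eqref{eq:parts} and \eqref{eq:kappa}, these terms sum to $O(\lambda^2Z)$.
\end{proof}

\subsection{The corrected sum}
Sample $h'$ from $\pi_\rho$, independently of the clocks. Let it evolve in the box $\{|u-v|\le L/4\}$ with the clocks and marks of $h$. The clocks it uses are distinct modulo $L$, so $h'$ is stationary. Fix a site $u_0$ just outside the box, and let
\[
\zeta(u)=h'(u)-h'(u_0)-\rho\cdot(u-u_0),\qquad G(u)=F(u)e^{-\lambda\bar\zeta(u)},
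\]
where $\bar\zeta$ is $\zeta$ truncated to $[-2\xi,2\xi]$. Thus $G=F(1+O(\lambda\xi))$ always. From now on $\cL$ is the generator of the pair $(h,h')$.

Call $h'$ \emph{good} if, when recentred at the site nearest to $v$, it is flat and satisfies the conclusion of Proposition \ref{prop:flux}. At each fixed time this fails only on a rare event. If $h'$ is good, then within distance $2L$ of $v$, both before and after one move,
\[
G=\varphi\,e^{\lambda d},\qquad\text{where}\quad\varphi(x)=\kappa(x)\,e^{\lambda[h'(u_0)+\rho\cdot(x-u_0)]} .
\]
The function $\varphi$ satisfies \eqref{eq:kappa}, and $\partial_3\varphi=\lambda(p_3-\rho_3)\varphi$. The ratio $\partial_1\partial_2\varphi/\varphi$ does not depend on $h'$.

\begin{Proposition}\label{prop:G}
There is a constant $C_2$ such that, if $h'$ is good,
\begin{multline*}
\cL\sum_uG(u)\le\frac12\sum_uF(u)\Big[-\frac{\partial_1\partial_2\varphi}\varphi+\lambda^2V(\rho)(p_3-\rho_3)\Big](u)\\
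+\frac\lambda2(\mathbf P-\mathbf N)+C_2\lambda^2\xi(\mathbf P+\mathbf N)+C\lambda^3\xi^4Z+L^4 .
\end{multline*}
\end{Proposition}

\begin{proof}
The towers of $h'$ near the box have length at most $\ell_0=o(L)$. So $\cT(u)\cup\cT'(u)$ is disjoint from the other translates of $\cT(u)$, and we may again treat each $u$ separately. Let $\Delta_u$ be the mean change of $\sum G$ due to $u$ at a ring. Then $\cL\sum G=\frac12\sum\Delta_u$. Call $u$ \emph{active} if $F(u^*)>1$.

\smallskip
\emph{Step 1: inactive sites.} Perform the move of $h$ first. An unblocked move with $\eps=-1$ contributes at most $-\lambda(1-C\lambda\xi)N_u$, since $\langle F\rangle_\cT\ge N_u$. If $\eps=1$, then both $\langle F\rangle_\cT$ and $N_u$ are at most $F(u^*)$.

A move of $h'$ can increase $G$ only if $\eps'=-1$. It then affects at most $\ell_0$ consecutive sites above $u^*$. At these sites $F\le2$, because $F(u^*)\le1$ and $\partial_3\log F\le\lambda p_3\le30\lambda\rho_3$ wherever $F>1$. Hence
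\[
\Delta_u\le-\lambda(1-C\lambda\xi)N_u+CF(u^*)+CL\,\mathbf 1_{|u-v|\le L}.
\]
The last two terms sum to $O(L^3)$ over the inactive sites.

\smallskip
\emph{Step 2: active sites.} Here $|u^*-v|\le L/100$, so the move of $h'$ is not blocked. The move of $h$ may be treated as unblocked, as explained above. Apply Lemma \ref{le:coup} with $\Theta(d)=e^{\lambda d}$. For large $L$,
\begin{equation}\label{eq:theta}
|\theta\varphi(u^*)-\lambda F(u^*)|\le2\lambda^2\xi F(u^*).
\end{equation}
Use \eqref{eq:coup1} at the sites within distance $\ell_0$ of $u^*$. Further away only $h$ moves, and there we keep the exact change. With \eqref{eq:coup2} this gives
\begin{equation}\label{eq:Delta}
\Delta_u\le\varphi(u^*)\Box e^{\lambda d}(u)+\langle g\rangle_\cT+\langle g'\rangle_{\cT'},
\end{equation}
where absent towers contribute zero, $g'(z)=-\eps'\theta(\varphi(z)-\varphi(u^*))$, and, for $z=u^*-\eps\ell e_3$,
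\[
g(z)=\begin{cases}\eps\theta(\varphi(z)-\varphi(u^*)),&\ell\le\ell_0,\\ (e^{\eps\lambda}-1)G(z)-\eps\theta\varphi(u^*),&\ell>\ell_0.\end{cases}
\]

Extend the sum of the first terms in \eqref{eq:Delta} to all $|u-v|\le L$, and sum by parts as in \eqref{eq:parts}. The added terms and the boundary terms are $O(L^2)$. By \eqref{eq:kappa} for $\varphi$, the result is
\[
-\sum_uF(u)\frac{\partial_1\partial_2\varphi}\varphi(u)+O(\lambda^3\xi Z+L^2).
\]

\smallskip
\emph{Step 3: the tower of $h$.} We claim that
\begin{equation}\label{eq:g}
g(z)\le\lambda\big(P(z)-N(z)\big)+C\lambda^2\xi\big(P(z)+N(z)\big).
\end{equation}
Suppose first that $\ell\le\ell_0$. Since $\varphi(z)/\varphi(u^*)=e^{\eps\lambda\rho_3\ell}F(z)/F(u^*)$, equations \eqref{eq:NP} and \eqref{eq:theta} give
\[
g(z)=\lambda(1+O(\lambda\xi))\big[-N(z)+F(z)\,|e^{\eps\lambda\rho_3\ell}-1|\big].
\]
Now use $\lambda\rho_3\ell\le4\lambda\xi$, $F(z)\le\underline F+N(z)$ and $\lambda\rho_3\ell\,\underline F\le P(z)$ to obtain \eqref{eq:g}.

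If $\ell>\ell_0$, then $|\zeta|\le\xi$ and \eqref{eq:theta} give
\[
g(z)\le-\lambda N(z)+2\lambda^2\xi\big(2\underline F+N(z)\big).
\]
In this range $4\lambda\xi\underline F\le P(z)$, so \eqref{eq:g} holds again.

\smallskip
\emph{Step 4: the tower of $h'$.} By Lemmas \ref{le:F}(b) and \ref{le:Phi}(b), within distance $\ell_0$ of an active $u^*$ we have $|\partial_3\varphi|\le C\lambda\rho_3\varphi$ and $|\partial_3^2\varphi|\le C\lambda^2\rho_3^2\varphi$. Taylor's formula and \eqref{eq:theta} yield
\[
\langle g'\rangle_{\cT'}=\lambda^2\,[F\,(p_3-\rho_3)\,j'](u)+O(\lambda^3\xi^2F(u)).
\]
Let $f=(F-1)^+(p_3-\rho_3)$. The sum over active sites is
\[
\lambda^2\sum_uf(u)j'(u)+O(\lambda^3\xi^2Z+L^3).
\]
The same two lemmas give $\|f\|_1\le C\rho_3Z$ and $\|\nabla_1f\|_1\le C\lambda\rho_3Z$.

In the upward direction we only have the one-sided bound $\nabla_3[(F-1)^+]\le C\lambda\rho_3F$. But $(F-1)^+$ has finite support, so in each column its total decrease equals its total increase. Since also $|\partial_3p_3|\le2p_3^2/R$, we get $\|\nabla_3f\|_1\le C\lambda\rho_3^2Z$.

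Proposition \ref{prop:flux} now gives
\[
\sum_uf(u)j'(u)\le V(\rho)\sum_uf(u)+C\lambda\xi^4Z .
\]
As $V(\rho)\le L$, replacing $f$ by $F(p_3-\rho_3)$ on the right costs $O(L^3)$. Adding the four steps proves the proposition.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{th:main}}\label{sec:end}

We have no a priori bound on the jump lengths of $h$, and hence none on $\mathbf P+\mathbf N$. To compensate, we add a small multiple of the uncorrected sum. Let
\[
Y=\sum_uG(u)+8C_2\lambda\xi\,Z,\qquad\text{so that}\quad Z/2\le Y\le2Z .
\]
Let $\partial_t$ act on the explicit time dependence, at fixed heights. Since $|\partial_tF|\le8\lambda F/R\le\lambda^2F$, we have $\partial_tY=\sum\partial_tF+O(\lambda^3\xi Z)$. Define
\begin{align*}
\mathcal M(u)&=\partial_tF(u)+\frac12F(u)\Big[-\frac{\partial_1\partial_2\varphi}\varphi+\lambda^2V(\rho)(p_3-\rho_3)\Big](u),\\
\mathcal Q&=\sum_u\mathcal M(u)+\Big(\frac\lambda2+C_2\lambda^2\xi\Big)(\mathbf P-\mathbf N)+\Big(C\lambda^3\xi^4-\frac1{2T}\Big)Z+3L^4 .
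\end{align*}
By Propositions \ref{prop:Z} and \ref{prop:G}, if $t<\tau$ and $h'$ is good then
\[
(\partial_t+\cL-1/T)Y\le\mathcal Q-1 .
\]
If $t<\tau$ and $h'$ is not good, both sides are $O(L^{C})$ by Lemma \ref{le:F}(a), and this event is rare. Dynkin's formula for $e^{-t/T}Y$ therefore gives
\begin{equation}\label{eq:Dynkin}
\frac1{2e}\,\mathbb E Z(\tau\wedge T)\le2Z(0)+1+\mathbb E\int_0^{\tau\wedge T}e^{-t/T}\mathcal Q\,dt .
\end{equation}
The process $h'$ no longer appears here. We integrate \eqref{eq:Dynkin} over $v\in[0,L)^2$ and $s\in I=[-L^3,T+L^3]$.

\begin{Proposition}\label{prop:cancel}
For $t<\tau\wedge T$ one has $\int_I\int_{[0,L)^2}\mathcal Q\,dv\,ds\le4L^6|I|$.
\end{Proposition}

\begin{proof}
All summands are invariant under simultaneous translation of $u$ and $v$ by $L\Z^2$. We may thus let $u$ range over one period and $v$ over $\R^2$. Writing $\partial^v_i$ for derivatives in $v$, we have
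\[
\partial^v_iF=\lambda(p_i-\rho_i)F\quad(i=1,2),\qquad\partial^v_3F=\lambda(\rho_3-p_3)F .
\]
The towers of $h$, and whether they are blocked, do not depend on $v$. The last identity therefore gives $\int(P_u-N_u)\,dv=0$ for every $u$.

Next, a direct computation shows that
\[
-F\,\frac{\partial_1\partial_2\varphi}\varphi=\lambda\rho_2\,\partial_1^vF-\lambda\,\partial_1^v(p_2F)+\frac{\partial_2w}w\,\partial_1^vF+\frac{\partial_1w}w\,\partial_2^vF-\frac{\partial_1\partial_2w}w\,F .
\]
Since $w=w(u)$, the three middle terms integrate to zero in $v$.

Finally, $\partial_tF=-\partial_sF-\lambda F\,\partial_s\Psi$. By Lemma \ref{le:F}, $F\le1$ at the endpoints of $I$ and on $\cN$. So Lemma \ref{le:reg}(c) gives
\[
\iint\partial_tF\le-\frac12\iint\big[\lambda\rho_2\,\partial_1^vF+\lambda^2V(\rho)(p_3-\rho_3)F\big]+CL^2|I| .
\]
The terms with $\rho_2$ and with $V$ cancel against those in $\mathcal M$, leaving
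\[
\iint\mathcal M(u)\le-\frac{\partial_1\partial_2w}{2w}(u)\iint F(u)+CL^2|I| .
\]
If $T_*=T$, the coefficient on the right is zero. In case \eqref{eq:confined} it is at most $-1/L^2=-1/T_*$ for $u\in\Lambda$, while $F(u)\le1$ for $u\notin\Lambda$. In both cases
\[
\iint\mathcal Q\le\Big(C\lambda^3\xi^4-\frac1{2T_*}\Big)\iint Z+4L^6|I| .
\]
Since $\lambda^3\xi^4=1/(T_*\log L)$, the bracket is negative for large $L$.
\end{proof}

By Lemma \ref{le:F}, $Z(0)\le CL^2$. Also $T\le L^A$ and $|I|\le3L^A$. Thus \eqref{eq:Dynkin} and Proposition \ref{prop:cancel} imply
\[
\mathbb E\iint Z(\tau\wedge T)\,dv\,ds\le L^{2A+10}.
\]

On the event $\{\tau\le T\}$ there is a site $u$ with $h(u,\tau)-a-\Gm(u,\tau)\ge R/2$. Let $(v,s)$ minimize $\Gamma(u,\tau;\cdot,\cdot)$. By \eqref{eq:decay}, $[s-1,s+1]\subset I$. On the unit cube centred at $(v,s)$ we have $F(u)\ge\frac12e^{\lambda R/2}=\frac12L^{B/2}$. By periodicity, $\iint Z(\tau)\ge\frac12L^{B/2}$. Markov's inequality gives
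\[
\mathbb P(\tau\le T)\le2L^{2A+10-B/2}=2L^{-A-1},
\]
which proves \eqref{eq:goal}.

On the complementary event, Lemma \ref{le:reg}(a) shows that, for all $u$ and all $t\le T$,
\[
h(u,t)-\psi(u,t)\le\delta_0+CR\log L=\delta_0+CB\,T_*^{1/3}\log^5L .
\]
The lower bound follows by reflection. This completes the proof of Theorem \ref{th:main}. \qed

\begin{thebibliography}{99}

\bibitem{AT} A. Aggarwal, F. Toninelli, \emph{Mixing times for Glauber dynamics of lozenge tilings of the hexagon}, arXiv:2605.26664.

\bibitem{AD} S. Armstrong, P. Dario, \emph{Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models}, arXiv:2203.14926.

\bibitem{CMT} P. Caputo, F. Martinelli, F. L. Toninelli, \emph{Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach}, Comm. Math. Phys. {\bf 311} (2012), 157--189.

\bibitem{CF} S. Chhita, P. L. Ferrari, \emph{A combinatorial identity for the speed of growth in an anisotropic KPZ model}, Ann. Inst. Henri Poincar\'e D {\bf 4} (2017), 453--477.

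\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. {\bf 27} (1992), 1--67.

\bibitem{EG} L. C. Evans, R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{FS} T. Funaki, H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. {\bf 185} (1997), 1--36.

\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres, B. Vir\'ag, \emph{Determinantal processes and independence}, Probab. Surv. {\bf 3} (2006), 206--229.

\bibitem{IS} H. Ishii, P. E. Souganidis, \emph{Generalized motion of noncompact hypersurfaces with velocity having arbitrary growth on the curvature tensor}, T\^ohoku Math. J. {\bf 47} (1995), 227--250.

\bibitem{Kenyon} R. Kenyon, \emph{Lectures on dimers}, IAS/Park City Math. Ser. {\bf 16}, Amer. Math. Soc., 2009, 191--230.

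\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, \emph{Dimers and amoebae}, Ann. Math. {\bf 163} (2006), 1019--1056.

\bibitem{Kr} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Math. USSR Sb. {\bf 10} (1970), 217--243.

\bibitem{Ku} N. N. Kuznetsov, \emph{Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation}, USSR Comput. Math. Math. Phys. {\bf 16} (1976), 105--119.

\bibitem{LT15} B. Laslier, F. L. Toninelli, \emph{Lozenge tilings, Glauber dynamics and macroscopic shape}, Comm. Math. Phys. {\bf 338} (2015), 1287--1326.

\bibitem{LT17} B. Laslier, F. L. Toninelli, \emph{Hydrodynamic limit equation for a lozenge tiling Glauber dynamics}, Ann. Henri Poincar\'e {\bf 18} (2017), 2007--2043.

\bibitem{LT} B. Laslier, F. L. Toninelli, \emph{Lozenge tiling dynamics and convergence to the hydrodynamic equation}, Comm. Math. Phys. {\bf 358} (2018), 1117--1149; arXiv:1701.05100.

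\bibitem{LT23} B. Laslier, F. Toninelli, \emph{The mixing time of the lozenge tiling Glauber dynamics}, Ann. H. Lebesgue {\bf 6} (2023), 907--940.

\bibitem{LeT} M. Legras, F. L. Toninelli, \emph{Hydrodynamic limit and viscosity solutions for a 2D growth process in the anisotropic KPZ class}, arXiv:1704.06581.

\bibitem{LRS} M. Luby, D. Randall, A. Sinclair, \emph{Markov chain algorithms for planar lattice structures}, SIAM J. Comput. {\bf 31} (2001), 167--192.

\bibitem{Nishikawa} T. Nishikawa, \emph{Hydrodynamic limit for the Ginzburg--Landau $\nabla\phi$ interface model with boundary conditions}, Probab. Theory Related Fields {\bf 127} (2003), 205--227.

\bibitem{OR} A. Okounkov, N. Reshetikhin, \emph{Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram}, J. Amer. Math. Soc. {\bf 16} (2003), 581--603.

\bibitem{Rez} F. Rezakhanlou, \emph{Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$}, Comm. Math. Phys. {\bf 140} (1991), 417--448.

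\bibitem{Spohn} H. Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Stat. Phys. {\bf 71} (1993), 1081--1132.

\bibitem{Wilson} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. {\bf 14} (2004), 274--325.

\bibitem{Zhang} X. Zhang, \emph{The domino shuffling height process and its hydrodynamic limit}, arXiv:1808.07409.

\end{thebibliography}
\end{document}
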